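\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbf{H}^2_{\mathbb C}}
\newcommand{\Hb}{\overline{\mathbf H}}
\newcommand{\PU}{\mathbf{PU}(2,1)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stein fillability and spherical CR uniformization]{Stein fillability and spherical CR uniformization of closed hyperbolic 3-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the contact 3-manifolds that occur at infinity of convex cocompact subgroups of $\PU$, torsion being allowed: they are exactly the Stein fillable ones. Moreover, every Stein fillable contact 3-manifold contains a link whose $\Z_3$-coned orbifold is a closed hyperbolic 3-orbifold with a uniformizable spherical CR-structure inducing the given contact structure. The filling can also be prescribed, so every compact Stein surface is diffeomorphic to a compactified quotient of the complex hyperbolic plane.
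\end{abstract}

\maketitle

\section{Introduction}

The group $G=\PU$ acts on the complex hyperbolic plane $\HH$ and on its boundary $\mathbb S^3$. A \emph{spherical CR-structure} on a 3-orbifold is a $(G,\mathbb S^3)$-structure. If $\Gamma<G$ is discrete with set of discontinuity $\Omega_\Gamma\subset\mathbb S^3$, then $\Omega_\Gamma/\Gamma$ is the \emph{3-orbifold at infinity} of $\Gamma$, and its spherical CR-structure is called \emph{uniformizable}. The group $\Gamma$ is \emph{convex cocompact} if
\[
\overline X_\Gamma=(\HH\cup\Omega_\Gamma)/\Gamma
\]
is compact. A basic problem is to decide which 3-orbifolds, and especially which hyperbolic ones, are found at infinity.

Schwartz \cite{Sch03} gave the first closed hyperbolic example. Uniformizations are also known for the complements of the Whitehead link and the figure eight knot, for several other link complements, and for families of Dehn fillings \cite{Sch07,DF,Ac,MX26,QA}. Ma and Xie \cite{MX} studied the hexagon group of Granier \cite{Gr}, and proved that its orbifold at infinity is the 3-sphere with a $\Z_3$-coned chain link. This confirmed the hyperbolicity conjectured by Kapovich \cite{Ka}. In these works the group, or a group to be deformed, is given first, and the topology is computed afterwards.

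We go in the opposite direction, and ask which 3-manifolds can take the place of the 3-sphere in the theorem of Ma and Xie. The underlying space of an orbifold at infinity is an oriented 3-manifold, and it inherits a contact structure from $\mathbb S^3$ (see Section \ref{sec:background}). We obtain a complete answer, contact structure included.

\begin{thm}\label{thm:main}
For a closed connected contact 3-manifold $(M,\xi)$, the following are equivalent.
\begin{enumerate}
\item $(M,\xi)$ is Stein fillable.
\item $(M,\xi)$ underlies the 3-orbifold at infinity of a convex cocompact subgroup of $\PU$.
\item There is a link in $M$ whose $\Z_3$-coned orbifold is a closed hyperbolic 3-orbifold, and is the orbifold at infinity of a convex cocompact subgroup of $\PU$ inducing $\xi$.
\end{enumerate}
\end{thm}

The main implication is (1)$\Rightarrow$(3). It follows from a 4-dimensional statement. By a \emph{compact Stein surface} we mean a connected Stein domain of complex dimension two.

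\begin{thm}\label{thm:stein}
Let $W$ be a compact Stein surface. There is a convex cocompact subgroup $\Gamma<\PU$ such that:
\begin{enumerate}
\item each nontrivial point stabilizer is $\Z_3$ or $\Z_3\times\Z_3$, generated by complex reflections;
\item $\overline X_\Gamma$ is orientation-preservingly diffeomorphic to $W$, and $\Omega_\Gamma/\Gamma$ is contactomorphic to $\partial W$;
\item the 3-orbifold $\Omega_\Gamma/\Gamma$ is hyperbolic.
\end{enumerate}
Infinitely many different 3-orbifolds arise in this way for each $W$.
\end{thm}

For example, every closed orientable Seifert manifold is Stein fillable with at least one orientation \cite{Gom}, so it underlies a uniformizable hyperbolic orbifold. This includes the 3-torus, which has no spherical CR-structure of its own \cite{Go83}. In contrast, the connected sum of the Poincar\'e sphere and its mirror image has no tight contact structure \cite{EH}, so it does not occur. This differs from real hyperbolic geometry, where every closed orientable 3-manifold underlies a hyperbolic orbifold \cite{HLMW}. By Selberg's lemma, each Stein fillable 3-manifold also has a regular branched cover which is a uniformizable closed hyperbolic 3-manifold. Torsion is essential to our method, and we do not decide which 3-manifolds are uniformizable with empty singular locus.

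No fundamental domain is computed. We start from a Schottky group and cut and paste three times. First we make a given Legendrian link locally an $\R$-circle, by inserting many small copies of $\Z_3\times\Z_3$. Next we attach a 2-handle along each component, using an $\R$-Fuchsian group to which complex reflections are added at the cone points. Finally we run a thin chain of complex reflections along a complicated arc. This leaves the underlying space unchanged and makes the orbifold hyperbolic.

The first step is a connected sum in the sense of Burns and Shnider \cite{BS}. Amalgams along an $\R$-Fuchsian element were used by Goldman, Kapovich and Leeb \cite{GKL}. The chain is an infinite version of Granier's polygon, and necklaces following a knot appear in \cite{GLT,DG}. The implication (2)$\Rightarrow$(1) is a standard consequence of \cite{BdO} for torsion-free groups.

\textbf{Outline of the paper}: Section \ref{sec:background} contains the background. In Section \ref{sec:fill} we prove (2)$\Rightarrow$(1). The three constructions occupy Sections \ref{sec:straight}, \ref{sec:handle} and \ref{sec:chain}. In Section \ref{sec:hyp} we prove hyperbolicity and finish the proofs.

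\section{Background}\label{sec:background}

\subsection{The two models}
We refer to \cite{Go} for complex hyperbolic geometry. Let $\Hb=\HH\cup\mathbb S^3$ be the closed unit ball in $\mathbb C^2$, with coordinates $(z,w)$. We scale the metric so that real planes have curvature $-1$. Let $P$ be the real plane $\{w=\bar z\}$. Its boundary is the $\R$-circle
\[
R=\{(e^{i\theta},e^{-i\theta})/\sqrt2\},
\]
oriented by $\theta$. The stabilizer of the oriented circle $R$ is $G_R\cong \mathbf{SO}_0(2,1)$. The curve $R$ is a Legendrian unknot. Its contact framing is the framing by the Clifford torus, which is $-1$ with respect to the Seifert framing. Orthogonal projection extends to a continuous $G_R$-equivariant map $\pi:\Hb\to P\cup R$. Over $P$ it is the disk bundle of the normal bundle $i\,TP$, and it is one-to-one over $R$.

In the Siegel model, $\Hb-\{\infty\}=\{(\eta,\zeta):\re\zeta\ge|\eta|^2\}$. We write $\eta=x+iy$, and use the dilations and translations
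\[
\delta_\lambda(\eta,\zeta)=(\lambda\eta,\lambda^2\zeta),\qquad
\tau_s(\eta,\zeta)=(\eta+s,\zeta+2s\eta+s^2)\qquad(\lambda>0,\ s\in\R).
\]
The boundary has coordinates $(\eta,\im\zeta)$ and contact form $d\im\zeta-2\im(\bar\eta\,d\eta)$. The $x$-axis together with $\infty$ is an $\R$-circle.

\subsection{Kleinian orbifolds}
A \emph{Kleinian orbifold} is a compact connected orbifold with boundary modeled on $(G,\Hb)$. The following standard fact takes care of discreteness in all our constructions.

\begin{lem}\label{lem:klein}
Every Kleinian orbifold $Y$ is isomorphic to $\overline X_\Gamma$ for a convex cocompact group $\Gamma\cong\pi_1^{\rm orb}(Y)$.
\end{lem}

\begin{proof}
If $\varrho$ is a defining function for $\partial Y$, then $|d\log\varrho|$ is bounded in the complex hyperbolic metric, by compactness. So $\inte Y$ is complete, and it equals $\HH/\Gamma$ with $\Gamma$ discrete. The developing map of $Y$ is a local homeomorphism which is injective on the interior, hence injective. Its image is open in $\Hb$, and $\Gamma$ acts on it properly. Thus $Y$ is a compact open subset of the connected space $\overline X_\Gamma$.
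\end{proof}

A finite subgroup of $G$ fixing a point of $\mathbb S^3$ is generated by a complex reflection. So the singular locus of $\partial Y$ is a link. Near a mirror $\{z=0\}$ of order $m$, we use $|z|e^{im\arg z}$ as a smooth normal coordinate on the underlying space. In this coordinate $|z|^2d\arg z+|w|^2d\arg w$ is a smooth contact form. This defines the underlying contact manifold of $\partial Y$. If the local groups are as in Theorem \ref{thm:stein}, the same coordinates make $Y$ a smooth 4-manifold.

A \emph{half-ball} in $Y$ is a 4-ball whose boundary is the union of a 3-ball in $\partial Y$ and a properly embedded 3-ball, its \emph{frontier}. An \emph{$\R$-curve} is a simple closed curve in the regular part of $\partial Y$ which is an arc of an $\R$-circle in every small chart.

\subsection{The group $F$}
Let $\omega=e^{2\pi i/3}$, and put
\[
a(z,w)=(\omega z,w),\quad b(z,w)=(z,\omega w),\quad F=\gen{a,b},\quad g=ab^{-1}.
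\]
The element $g\in G_R$ rotates $P$ by $2\pi/3$. The point $p=(1,1)/\sqrt2$ lies in the sector
\[
\mathcal S=\{|z|,|w|>1/2,\ \ |\arg z|,|\arg w|<\pi/6\}\cap\Hb,
\]
whose $F$-translates are pairwise disjoint.

Choose a smooth family of odd, orientation-preserving diffeomorphisms $\kappa_r:\R/\frac{2\pi}3\Z\to\R/2\pi\Z$ with the following properties. For small $r$, $\kappa_r(\theta)=3\theta$. For $r\ge1/2$, the map $\kappa_r$ does not depend on $r$, and $\kappa_r(\theta)=\theta$ when $|\theta|\le\pi/6$. Set
\[
\phi(re^{i\theta})=re^{i\kappa_r(\theta)},\qquad \Phi(z,w)=(\phi(z),\phi(w)).
\]
Then $\Phi$ induces an orientation-preserving diffeomorphism $\Hb/F\to\Hb$. It is the identity on $\mathcal S$, and it takes the singular set to $\{zw=0\}$. It takes $R/\gen g$ to $R$, and it respects the contact planes along this curve.

\subsection{Rescaling along a Legendrian curve}
Let $\alpha(t)$ be a compact smooth Legendrian curve in the regular part of $\partial Y$. Choose a smooth family of Siegel charts $\psi_t$ taking $\alpha(t)$ to the origin and $\alpha'(t)$ to $\partial_x$. Such a family exists because the possible charts at each $t$ form a contractible set. Put $\psi^\epsilon_t=\delta_{1/\epsilon}\psi_t$.

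\begin{lem}\label{lem:rescale}
As $\epsilon\to0$, uniformly in $t$ and for bounded $s$, the curve $s\mapsto\psi_t^\epsilon(\alpha(t+\epsilon s))$ converges in $C^1$ to the $x$-axis, and $\psi_t^\epsilon(\psi^\epsilon_{t+\epsilon s})^{-1}\to\tau_s$ in $G$.
\end{lem}

\begin{proof}
The $\eta$-coordinate converges to $s$, and the Legendrian condition then gives $\im\zeta\to0$. Write $\psi_t\psi_{t+\epsilon s}^{-1}=nm$, where $n$ is a Heisenberg translation and $m$ fixes the origin. Then $m\to1$. By the first claim, $\delta_{1/\epsilon}n\delta_\epsilon\to\tau_s$. Conjugation by $\delta_{1/\epsilon}$ fixes the Levi factor of the stabilizer of the origin and contracts its unipotent radical. Hence $\delta_{1/\epsilon}m\delta_\epsilon\to1$.
\end{proof}

\subsection{Contact topology}
We use the following known results. Contact structures are positive.
\begin{enumerate}
\item[(C1)] A compact Stein surface is obtained from a 1-handlebody by attaching 2-handles along a Legendrian link in the standard $\#_k\mathbb S^1\times\mathbb S^2$, with framing one less than the contact framing. Its contact boundary is the Legendrian surgery on that link \cite{El90,Gom}.
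\item[(C2)] The contact boundary of a compact complex surface with connected strictly pseudoconvex boundary is Stein fillable \cite{BdO}. Stein fillable contact structures are tight \cite{Ge}.
\item[(C3)] Two tight contact structures on a 3-ball that agree near the boundary are isotopic relative to the boundary. Up to isotopy, $\#_k\mathbb S^1\times\mathbb S^2$ has one tight contact structure \cite{El92,Ge}.
\item[(C4)] Two tight contact structures on a solid torus are isotopic relative to the boundary if they agree near it, and it is convex with two longitudinal dividing curves \cite{Ho}.
\end{enumerate}

\section{The orbifold at infinity is Stein fillable}\label{sec:fill}

\begin{prop}\label{prop:fill}
If $Y$ is a Kleinian orbifold with nonempty connected boundary, then the underlying contact manifold of $\partial Y$ is Stein fillable. In particular it is tight.
\end{prop}

\begin{proof}
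Write $Y=\overline X_\Gamma$. The interior is a normal complex surface, which is smooth near $\partial Y$. The boundary is smooth and strictly pseudoconvex in holomorphic coordinates except along the singular link. We round it off there.

A singular circle of order $m$ lifts to a whole $\mathbb C$-circle with finite stabilizer, or to an arc of a $\mathbb C$-circle joining the fixed points of a loxodromic element. In the first case, put $w=e^{i\lambda}$ and $z=\sqrt2\,ve^{i\lambda/2}$ in the ball. In the second, put $\zeta=-ie^{\lambda}$ and $\eta=ve^{\lambda/2}$ in the Siegel model. Write $\lambda=s+i\theta$. Near the circle, $\HH$ becomes $\{|v|^2<\sinh\theta\}$ or $\{|v|^2<\sin\theta\}$. The stabilizer acts by real translations of $\lambda$ combined with rotations of $v$.

In the holomorphic coordinate $u=v^m$, the boundary is a graph $\theta=f_0(|u|)$. Here $f_0\sim|u|^{2/m}$, and $f_0$ is strictly subharmonic for small $u\ne0$. For small $\epsilon>0$, let $f$ be a regularized maximum of $f_0$ and $\epsilon+|u|^2$ on a small disk. Then $f$ is smooth, radial and strictly subharmonic, and $f=f_0$ near the edge of the disk. So the hypersurface $\theta=f(|u|)$ is smooth and strictly pseudoconvex.

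With $r=|u|$, the new and old contact forms are
\[
ds+rf'(r)\,d\arg u\qquad\text{and}\qquad ds+rf_0'(r)\,d\arg u .
\]
Both coefficients increase strictly from $0$, and they agree near the edge. The square root of each coefficient is a smooth polar radius on the corresponding manifold. Matching these radii gives a contactomorphism. Now resolve the interior singular points and apply (C2).
\end{proof}

\section{Straightening a Legendrian link}\label{sec:straight}

Fix a small round half-ball $E\subset\mathcal S$ centered at $p$, and let $D$ be the closure of $\Hb-E$. The $F$-translates of $E$ are disjoint. So the orbifold
\[
D'=\Big(\bigcap_{f\in F}fD\Big)\Big/F
\]
is isomorphic to $D$ near the frontier, and $\Phi$ identifies its underlying space with $D$. Suppose that $hD$, with $h\in G$, lies in a regular chart of a Kleinian orbifold. Replacing $hD$ by a copy of $D'$ gives a new Kleinian orbifold. We call this \emph{inserting the plug $h$}. The map $h\Phi h^{-1}$ identifies the new underlying space with the old one. The orbifold fundamental group acquires a free factor $F$, and the singular link acquires a Hopf link inside a ball.

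The oriented circle $R$ enters $D$, and next meets the $F$-orbit of $E$ at $gE$. The same holds for each $\R$-circle $R'$ near $R$. So $R'$ passes through $D'$ and leaves along $g^{-1}R'$. One plug does not give full control of the outgoing circle, but two do.

\begin{lem}\label{lem:correct}
Let $g_1,g_2\in G_R$ be rotations of order three about distinct points of $P$. For oriented $\R$-circles $R',R''$ close to $R$, there are $k_1,k_2\in G$ such that
\[
(k_2g_2^{-1}k_2^{-1})(k_1g_1^{-1}k_1^{-1})R'=R'',
\]
and $k_1,k_2\to1$ as $R',R''\to R$.
\end{lem}

\begin{proof}
The tangent space at $R$ to the space $G/G_R$ of oriented $\R$-circles is $\mathfrak p=\mathfrak{su}(2,1)/\mathfrak{so}(2,1)$. As a $G_R$-module, this is the space of traceless quadratic forms on $\R^{2,1}$, and it is self-dual. Differentiate the left side with respect to $(k_1,k_2)$ at $k_1=k_2=1$, $R'=R$. After applying $\Ad g_2$, the image of the derivative is
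\[
(1-\Ad g_1^{-1})\mathfrak p+(1-\Ad g_2^{-1})\mathfrak p .
\]
Its annihilator consists of the forms fixed by both $g_1$ and $g_2$. A circle of rotations acts on $\mathfrak p$ with weights $0,\pm1,\pm2$, so a form fixed by $g_i$ is fixed by all rotations with the same center. These two circles generate $G_R$, which fixes no nonzero element of $\mathfrak p$. Thus the derivative is onto, and the implicit function theorem applies.
\end{proof}

\begin{prop}\label{prop:straight}
Let $K$ be a Legendrian link in the regular part of $\partial Y_0$, where $Y_0$ is a Kleinian orbifold. By inserting plugs arbitrarily near $K$, one obtains a Kleinian orbifold $Y_1$ and a link $K'\subset\partial Y_1$ of $\R$-curves with loxodromic holonomy. Under the identification of underlying spaces, $K'$ is $C^1$-close to $K$ and has the same contact framing.
\end{prop}

\begin{proof}
It suffices to treat one component $K(t)$, $t\in\R/\Z$. Identify $R$ with the $x$-axis. Since $D$ misses a neighborhood of $p\in R$, there are $h_1,h_2\in G_R$ for which $h_1D$ and $h_2D$ are disjoint small sets near the points $x=1/3$ and $x=2/3$ of this axis. The rotations $g_i=h_igh_i^{-1}$ have distinct centers.

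Let $\epsilon=1/l$ for a large integer $l$, and consider the charts $\varphi_j=\psi^\epsilon_{j\epsilon}$, $j\in\Z/l\Z$. Let $R_j$ be the $x$-axis of $\varphi_j$. It passes through $K(j\epsilon)$. By Lemma \ref{lem:rescale}, in the chart $\varphi_j$ the circle $R_{j+1}$ tends to $R$, uniformly in $j$. Apply Lemma \ref{lem:correct} in this chart to $R_j$ and $R_{j+1}$, and insert the plugs $k_1h_1$ and $k_2h_2$. For large $l$ all the plugs are disjoint, by Lemma \ref{lem:rescale} and because $K$ is embedded. Starting from $K(j\epsilon)$, follow $R_j$ through these two plugs. The path leaves along $R_{j+1}$ and reaches $K((j+1)\epsilon)$. These paths form a closed curve $K'$ which is locally an $\R$-circle.

Suppose first that $k_1=k_2=1$ and $R_{j+1}=R$. Then the identification of underlying spaces takes the $j$-th path, with its contact planes, to the $x$-axis with its contact planes. By continuity, the actual path and planes converge to these as $l\to\infty$. Undoing the dilation only brings tangent lines and planes closer to the horizontal. So $K'$ is $C^1$-close to $K$, and the planes along $K'$ are close to those along $K$. In particular, $K'$ is simple and has the same framing.

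Project $\pi_1^{\rm orb}(Y_1)$ onto the free product of the groups of two consecutive plugs. The class of $K'$ maps to a product of nontrivial elements of the two factors, which has infinite order. By Lemma \ref{lem:klein}, the holonomy of $K'$ is an element of infinite order in a convex cocompact group. Hence it is loxodromic.
\end{proof}

\section{The 2-handles}\label{sec:handle}

Let $\gamma\in G_R$ be hyperbolic. Its fixed points divide $R$ into two open arcs $K^+$ and $K^-$. For $d>0$, the curve at distance $d$ from the axis, on the side of $K^+$, divides $P$ into two parts. Their preimages under $\pi$ give closed neighborhoods $U_d^+$ of $K^+$ and $U_d^-$ of $K^-$ in $\Hb-\operatorname{Fix}\gamma$, with a common frontier. Modulo the one-parameter group through $\gamma$, this frontier is a disk dividing a 3-ball. So $U^\pm_d/\gen\gamma$ is a tubular neighborhood of $K^\pm/\gen\gamma$, and the invariant framing is the contact framing. As $d\to\infty$, the set $U_d^+/\gen\gamma$ shrinks to $K^+/\gen\gamma$.

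We need a 4-ball that contains the large neighborhood $U^-_d/\gen\gamma$. Let $\Delta\subset P$ be the disk about the origin with radius $\rho_0$, where $\cosh^2\rho_0=3$. Let $T$ be the closure of $\Hb-\pi^{-1}(\Delta)$. This is a tubular neighborhood of $R$, and its rotation-invariant framing is the contact framing.

\begin{lem}\label{lem:T}
If $f\in F-\gen g$, then $fT\cap T=\emptyset$.
\end{lem}

\begin{proof}
Use unitary coordinates $Z_1=(z+w)/\sqrt2$, $Z_2=(z-w)/(i\sqrt2)$, in which $P$ is real. The function $q=2zw=Z_1^2+Z_2^2$ is invariant under the rotations of $P$, and $q=1$ on $R$. The fiber of $\pi$ over $(s,0)$, with $s=\tanh\rho$, consists of the points
\[
\frac{(s+iy_1,\ i\sqrt{1-s^2}\,y_2)}{1+isy_1},\qquad y_1^2+y_2^2\le1 .
\]
At such a point,
\[
1-q=\frac{(1-s^2)(1+y_1^2+y_2^2)}{(1+isy_1)^2}.
\]
Hence $|1-q|\le2/\cosh^2\rho_0=2/3<\sin(\pi/3)$ on $T$, so $q\neq0$ and $|\arg q|<\pi/3$ there. But $f$ multiplies $q$ by $\omega^{\pm1}$.
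\end{proof}

\begin{lem}\label{lem:surface}
For all $\ell,d>0$ there is a hyperbolic disk with geodesic boundary of length $\ell$ and cone points of order three, in which the closed $d$-collar of the boundary and the closed $\rho_0$-disks about the cone points are embedded and pairwise disjoint.
\end{lem}

\begin{proof}
For large $k$, take the quadrilateral with angle $\pi/3$ at a vertex $v$, angle $\pi/k$ at an adjacent vertex $o$, and right angles at the ends of the opposite side $e$, which has length $\ell/2k$. Double it along the three sides other than $e$, and take the $k$-fold cyclic cover branched at $o$. This is a disk with boundary length $\ell$ and $k$ cone points of order three.

As $k\to\infty$, the quadrilateral converges to the triangle with angles $\pi/3,0,0$, and $e$ converges to the ideal vertex that is not on the side $vo$. So the distance from $e$ to $vo$ tends to infinity. The altitude $\rho$ from $v$ in the limit triangle satisfies $\cosh\rho=1/\sin(\pi/6)=2$, so $\rho>\rho_0$. The lemma follows for large $k$.
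\end{proof}

The \emph{standard handle} is $\pi^{-1}(\Delta)=\Hb-\inte T$, with the invariant framing of its frontier. It is the disk bundle $i\,T\Delta$, and the framing is $i$ times the tangent field of $\partial\Delta$.

\begin{prop}\label{prop:cap}
For all $\gamma$ and $d$, there is a Kleinian orbifold $Y_\gamma$ whose regular part contains $U^-_d/\gen\gamma$, such that the closure of the complement of $U^-_d/\gen\gamma$, with its framed frontier, is diffeomorphic to the standard handle.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:surface} with $\ell$ the translation length of $\gamma$, and attach a funnel. The result is $P/\Gamma_0$ for a convex cocompact group $\Gamma_0<G_R$ containing $\gamma$. The projection $\pi$ descends to $\overline X_{\Gamma_0}$. The part over the funnel and the $d$-collar is $U_d^-/\gen\gamma$. The part over each $\rho_0$-disk is $(\Hb-\inte T)/\gen g$.

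By Lemma \ref{lem:T}, $T/\gen g$ embeds in $\Hb/F$. So we may replace each copy of $(\Hb-\inte T)/\gen g$ by
\begin{equation}\label{eq:Z}
Z=(\Hb/F)-\inte(T/\gen g).
\end{equation}
This defines $Y_\gamma$.

The map $\Phi$ takes $R/\gen g$ to $R$ and preserves the contact framing. By uniqueness of tubular neighborhoods, $Z$ is diffeomorphic to the standard handle, respecting orientation and framing. The complement of $U^-_d/\gen\gamma$ therefore consists of the disk bundle $i\,TS$ over a planar surface $S$, with a copy of $i\,T\Delta$ glued over each inner boundary circle. The gluings match the tangent framings. The result is the tangent disk bundle of a smooth disk, framed by the tangent field of the boundary. This is the standard handle.
\end{proof}

\begin{prop}\label{prop:Y2}
For each compact Stein surface $W$, there is a Kleinian orbifold $Y_2$ satisfying (1) and (2) of Theorem \ref{thm:stein}. Its singular link $L\subset\partial Y_2$ has at least two components, and $[L]=0$ in $H_1(\partial Y_2;\Z_2)$.
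\end{prop}

\begin{proof}
Describe $W$ as in (C1), with $k$ one-handles. Remove from $\Hb$ the interiors of $2k$ small disjoint half-balls $h_iD$ and $h_i'E$, and glue their frontiers by $h_i'h_i^{-1}$. This gives a Kleinian 1-handlebody $Y_0$. Its boundary is tight by Proposition \ref{prop:fill}, hence standard by (C3). So we may regard the attaching link $K$ of $W$ as a Legendrian link in $\partial Y_0$. Fix a standard neighborhood $\nu$ of $K$. Each component of $\partial\nu$ is convex, with two dividing curves that give the contact framing.

Apply Proposition \ref{prop:straight}, changing $\partial Y_0$ only inside $\nu$. A component of $K'$ lifts to an arc of an $\R$-circle in the set of discontinuity, invariant under its holonomy $\gamma$. After conjugation, $\gamma\in G_R$ and this arc is $K^+$. For large $d$, the sets $U_d^+/\gen\gamma$ of the different components embed disjointly in the regular part of $Y_1$, and they meet the boundary inside $\nu$. Remove their interiors, and glue in the corresponding pieces $Y_\gamma-\inte(U^-_d/\gen\gamma)$. The pieces lie on opposite sides of the common frontier, so we obtain a Kleinian orbifold $Y_2$.

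By Proposition \ref{prop:cap}, this attaches a 2-handle along each component of $K'$. Seen from the boundary of the handle, the framing of its core is the Seifert framing of $R$, which is the invariant framing plus one. The gluing reverses the orientation of the solid torus. So the attaching framing is the contact framing minus one, and $Y_2\cong W$.

The contact structure of $\partial Y_2$ is tight by Proposition \ref{prop:fill}, and it agrees with that of $\partial Y_0$ outside $\nu$. Each component of $\nu$ has been replaced by a solid torus in which the dividing curves are longitudes. Legendrian surgery gives another tight structure with the same description. By (C4), $\partial Y_2$ is contactomorphic to $\partial W$.

If $K$ is empty, insert one plug. This does not change the contact structure, by Proposition \ref{prop:fill} and (C3). Finally, the singular circles of a plug lie in a ball. The two singular circles of a piece \eqref{eq:Z} both link $R/\gen g$ once, so they are homologous modulo two in the solid torus $Z\cap\partial Y_2$. Hence $[L]=0$.
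\end{proof}

\section{A chain of complex reflections along an arc}\label{sec:chain}

The plugs and handles produce essential tori in $\partial Y_2$. We will destroy them by adding a chain to the singular link.

\subsection{The periodic chain}
In the closed unit disk, take the geodesic crossing the real axis orthogonally at $1/\sqrt2$. Let $\Pi$ be the closed half-plane that it bounds and that misses $0$. On $\Pi$ we have
\begin{equation}\label{eq:Pi}
|\arg z|\le\arccos(2\sqrt2/3)<\pi/6,\qquad |z|\ge1/\sqrt2,
\end{equation}
with equality in the second inequality only at $z=1/\sqrt2$. Hence the half-balls
\[
H^-=\{z\in\Pi\}\cap\Hb,\qquad H^+=\{w\in\Pi\}\cap\Hb
\]
meet only at $p$. They are invariant under $b$ and $a$ respectively.

Let $\sigma(z,w)=(w,z)$, and let $\sigma'$ be the complex reflection of order two in the line $z=1/\sqrt2$. Then $\sigma'$ commutes with $b$, and exchanges $H^-$ with the closure of its complement. Both involutions preserve the real plane $\R^2\cap\HH$, and reflect it in geodesics ending at $p$. So $\tau=\sigma\sigma'$ is a parabolic translation along the boundary of this plane, and $\tau b\tau^{-1}=a$. Put $\gamma_j=\tau^jb\tau^{-j}$, with mirror $C_j$. Consecutive mirrors are orthogonal, and $C_{j-1}$, $C_{j+1}$ are ultraparallel. Let $\Sigma_j$ be the frontier of $\tau^jH^-$. It is $\gamma_j$-invariant, and $\Sigma_1$ is the frontier of $H^+$.

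Choose Siegel coordinates with $p=\infty$, $\tau=\tau_1$ and $C_0=\{\zeta=1/2\}$. Then $\Sigma_0$ is given by $\re(\eta(\bar\zeta+1/2))=0$. The functions $y$, $v=\im\zeta-2xy$ and $h=\re\zeta-|\eta|^2$ are invariant under all $\tau_s$, and in these terms the equation reads
\[
x(x^2+3y^2+h+1/2)+yv=0 .
\]
The left side is strictly increasing in $x$, so $\Sigma_0-\{p\}$ is a graph over the half-space $\R^3_+=\{(y,v,h):h\ge0\}$. This identifies $\Hb-\{p\}$ with $\R\times\R^3_+$, in such a way that $\Sigma_j-\{p\}=\{j\}\times\R^3_+$.

Let $N$ be the tube $\{y^2+v^2+h^2\le r^2\}$. The \emph{block} $N_j$ is its part between $\Sigma_j$ and $\Sigma_{j+1}$. It has two \emph{side faces} $D_j=N\cap\Sigma_j$ and $D_{j+1}$, an \emph{outer face} on the frontier of $N$, and an \emph{ideal face} in $\mathbb S^3$. The closure of $\Hb-N_0$ is $H^-\cup A\cup H^+$, where $A$ is the closure of the part between $\Sigma_0$ and $\Sigma_1$ that lies outside $N$. As $r\to\infty$, the set $A$ shrinks to $p$. Fix $r$ so large that $A\subset\mathcal S$. Define
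\[
N_0'=\Big(\bigcap_{f\in F}fN_0\Big)\Big/F,\qquad
D_j'=\Big(\bigcap_{k}\gamma_j^kD_j\Big)\Big/\gen{\gamma_j}.
\]

\begin{lem}\label{lem:block}
The map $\Phi$ induces a diffeomorphism $N_0'\to N_0$. Near the outer face, $N_0'$ is isomorphic to $N_0$. The side faces of $N_0'$ are $D_0'$ and $D_1'$, and near $D_j'$ the orbifold $N_0'$ is a one-sided neighborhood of $D_j'$ in $\Hb/\gen{\gamma_j}$.

This description of the faces, and the diffeomorphism type of $N_0'$ with its singular set, persist under small smooth perturbations of $N_0$, $\gamma_0$ and $\gamma_1$. Here we require that $\gamma_0,\gamma_1$ remain commuting complex reflections of order three, and that $\Sigma_j$ remain $\gamma_j$-invariant.
\end{lem}

\begin{proof}
By \eqref{eq:Pi}, $\phi$ is the identity on $\Pi$. It also preserves absolute values. So $\Phi(H^\pm)=H^\pm$, and $\Phi$ is the identity on $A$. This gives the first claim.

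Let $X$ be a point of $D_0$, and let $f\notin\gen b$. The $z$-coordinate of $fX$ lies in $\omega^{\pm1}\Pi$, so $fX\notin H^-\cup A$. Also $fX\notin H^+$ unless $X\in Fp$, which is excluded if $X\in\bigcap_kb^kD_0$. So this compact set lies in the interior of $f^{-1}N_0$. The other side face is symmetric.

Next let $X$ lie in the outer face, and let $f\ne1$. Then $fX\notin\mathcal S$, so $fX\notin A$. By \eqref{eq:Pi}, $fX\in H^-$ only if $X\in\Sigma_0$ and $f\in\gen b$, and similarly for $H^+$.

Thus the only contacts among the translates of the faces, on the boundary of $\bigcap fN_0$, come from the invariance of $\Sigma_j$ under $\gamma_j$. This gives the description of the faces. That invariance is assumed to persist. All the other conditions, including transversality of the faces to the mirrors, are open conditions on compact sets.
\end{proof}

\subsection{Following an arc}

\begin{prop}\label{prop:chain}
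Let $\alpha\subset\partial Y_2$ be an arc joining two components of $L$, and otherwise disjoint from $L$. For arbitrarily large $n$, there is a half-ball $V\subset Y_2$ with the following properties.
\begin{enumerate}
\item After an isotopy of $\alpha$, the set $V\cap\partial Y_2$ is a regular neighborhood of the union of $\alpha$ and two short arcs of $L$.
\item One obtains a Kleinian orbifold $Y_3$ by replacing $V$ with a row $V'$ of $n$ orbifolds diffeomorphic to $N_0'$, glued along their side faces. The frontier of $V'$ consists of the outer faces and the two extreme side faces.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The ends.} Let $H_0^+$ be the closure of $\Hb-H^-$. The centralizer of $b$ moves $H_0^+$ into any neighborhood of a point of $\partial C_0$. So a neighborhood of $H_0^+/\gen b$ embeds in $Y_2$ near the initial point of $\alpha$. In the same way, we embed a neighborhood of $H^-/\gen b$ near the terminal point.

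Isotope $\alpha$ to a Legendrian arc of the following form. It starts on $\partial C_0$, and follows the positive $x$-axis to $p$ and slightly beyond along the same $\R$-circle. It ends in the symmetric way, and in between it avoids both half-balls.

The $b$-translates of $H^+$ are disjoint, so the blocks $N_1,N_2,\dots$ embed in the regular part of $Y_2$. In place of $N_0$ we use
\[
V_0=\Big(\bigcap_kb^kN_0\Big)\Big/\gen b\subset Y_2 .
\]
The map $(z,w)\mapsto(z,\phi(w))$ identifies $V_0$ with $N_0$. The side faces of $V_0$ are $D_0'$ and $D_1$, and its outer face is that of $N_0$. The arc $\partial C_0\cap N_0$ bounds, together with an arc of $D_0$, a flat half-disk in the plane $\im\zeta=0$, and this plane contains the $x$-axis. So the ideal face of $V_0$ is a regular neighborhood of its intersection with $L\cup\alpha$. The terminal end is treated symmetrically.

\emph{The charts.} We construct charts $\varphi_0,\dots,\varphi_n$ along $\alpha$, depending on a large integer $l$, such that
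\begin{equation}\label{eq:charts}
\varphi_j\varphi_{j+1}^{-1}\to\tau\quad\text{uniformly in $j$, as }l\to\infty .
\end{equation}
For $j<l$, take $\varphi_j=\tau^{-j}$ in the initial half-ball. Make the symmetric choice for the last $l$ charts.

Let $\iota$ be the element of $G$ that preserves the $x$-axis together with $\infty$, and acts on it by $x\mapsto-1/x$. It gives a regular chart at $p$. Parametrize $\alpha$ near $p$ by $t=-1/x$, and put $\psi_t=\tau_{-t}\iota$ there. Do the same near the corresponding point $\alpha(t_1)$ at the other end, and extend the family $\psi_t$ along the arc. Divide $[-1/l,\,t_1+1/l]$ into equal steps of length $\epsilon=l^{-2}(1+o(1))$, so that $n$ is even. Use the charts $\psi^\epsilon_t$ at the division points as $\varphi_l,\dots,\varphi_{n-l}$.

In the middle, \eqref{eq:charts} is Lemma \ref{lem:rescale}. At the first junction, the element $\delta_{l^2}\tau_{1/l}\,\iota\,\tau^l$ acts on the $x$-axis by $x\mapsto lx/(l+x)$. So it tends to the identity in $G$, which gives \eqref{eq:charts} there. The second junction is symmetric.

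\emph{The blocks.} For even $j$, let the $j$-th mirror be $C_0$ in the chart $\varphi_j$. For odd $j$, let it be the common perpendicular complex line of its two neighbors. This line depends smoothly on them. So, after a change of the odd charts that tends to the identity, the $j$-th mirror is $C_0$ in $\varphi_j$ for every $j$. Consecutive mirrors are now exactly orthogonal. Let $\gamma_j$ and $\Sigma_j$ be $b$ and $\Sigma_0$ in the chart $\varphi_j$.

By \eqref{eq:charts}, the copies of $N$ in consecutive charts are $C^\infty$-close on bounded sets. Interpolate between their frontiers to get a single tube, and cut it along the $\Sigma_j$ into blocks $N_j$. Nothing changes near the two ends, where we use $V_0$ and its counterpart. In the chart $\varphi_j$, the data $(N_j,\gamma_j,\gamma_{j+1})$ converge to the model.

For large $l$, non-adjacent blocks are disjoint. Within one end this is true in the model. For indices at bounded distance it follows from \eqref{eq:charts}. A fixed block near an end is compact and misses the part of $\alpha$ followed by the middle blocks. In the remaining cases both blocks are small, and their Carnot--Carath\'eodory size is much smaller than their distance along the embedded Legendrian arc $\alpha$. The union $V$ of the blocks is therefore a half-ball satisfying (1).

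Replace the $j$-th block by $N_j'=\big(\bigcap fN_j\big)/\gen{\gamma_j,\gamma_{j+1}}$, where $f$ runs over $\gen{\gamma_j,\gamma_{j+1}}$. By Lemma \ref{lem:block}, $N_{j-1}'$ and $N_j'$ lie on opposite sides of the same face $D_j'$ in $\Hb/\gen{\gamma_j}$, so they glue together. Their outer faces are those of $V$. The extreme faces $D_0'$ and $D_n'$ are also those of $V$. Hence the result is a Kleinian orbifold.
\end{proof}

\section{Hyperbolicity of the 3-orbifold at infinity}\label{sec:hyp}

Let $M$ be the underlying space of $\partial Y_2$. A theorem of Myers \cite{My} says that a proper arc in a compact orientable 3-manifold with no spherical boundary components is homotopic, relative to its ends, to an arc whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. Apply it to the exterior of $L$. We get an arc $\alpha$ joining two components of $L$, such that the exterior $X$ of $L\cup\alpha$ has these four properties.

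Let $Y_3$ be given by Proposition \ref{prop:chain}. Write $\mathcal O=\partial Y_3$, and let $L'$ be its singular link.

\begin{lem}\label{lem:same}
The orbifold $Y_3$ satisfies (1) and (2) of Theorem \ref{thm:stein}, and $[L']=0$ in $H_1(M;\Z_2)$.
\end{lem}

\begin{proof}
The new local groups are conjugate to subgroups of $F$ generated by complex reflections. The space $V'$ is a row of 4-balls glued along 3-balls, so it is a 4-ball. Its frontier is the same 3-ball as that of $V$. Hence $Y_3\cong Y_2$. The two contact structures on $M$ agree outside a 3-ball, and both are tight by Proposition \ref{prop:fill}. So they are isotopic by (C3). The links $L$ and $L'$ also agree outside a 3-ball, so they are homologous modulo two.
\end{proof}

\begin{lem}\label{lem:link}
For large $n$, the manifold $M-L'$ has a complete finite-volume metric of pinched negative curvature.
\end{lem}

\begin{proof}
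The outer faces of $V'$ meet $M$ in an annulus. Let $c$ be its core curve. Each side face meets $M$ in a disk, which meets $L'$ twice. Removing $L'$ and a thin neighborhood of the annulus turns these $n+1$ disks into thrice-punctured spheres. They cut $M-(L'\cup c)$ into the manifold $X$ and the ideal faces of the $n$ blocks, with the singular arcs removed.

On $X$, take as parabolic locus the boundary tori and three annuli on the boundary component of genus two. The cores of these annuli are the meridian of $\alpha$ and the meridians of the two components of $L$ that $\alpha$ joins. By the choice of $\alpha$ and Thurston's hyperbolization theorem \cite{Ka01}, $X$ is hyperbolic of finite volume, and the two thrice-punctured spheres form its totally geodesic boundary.

By $\Phi$, the piece coming from a block is the complement in $\mathbb S^3$ of $H^-\cup A\cup H^+$ and the Hopf link $\{zw=0\}$. The loxodromic flow along the real $z$-axis shrinks $H^-$ to a small ball about $(1,0)$. It preserves the circle $\{w=0\}$ and the $\R$-circle in $\R^2$. The same holds for $H^+$ with $z$ and $w$ exchanged. So this piece is the exterior of the union of the Hopf link and the arc $\{(\cos\theta,\sin\theta):0\le\theta\le\pi/2\}$. In other words, it is a cylinder containing a clasp, with both ends of each strand on one side face. It is thus the Whitehead link complement cut open along the twice-punctured disk bounded by one component. By \cite{Ad}, it is hyperbolic with totally geodesic boundary.

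A homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry. So the pieces glue to a complete finite-volume hyperbolic structure on $M-(L'\cup c)$. In each piece, choose a neighborhood of the cusp corresponding to $c$, bounded by a flat annulus of the same small circumference. This circumference can be chosen independently of $n$. The neighborhoods fit together into an embedded cusp. The meridian of $c$ crosses the annuli of all $n$ blocks, so its length exceeds $2\pi$ for large $n$. The Gromov--Thurston $2\pi$ theorem \cite{BH} now gives the required metric on the filling $M-L'$.
\end{proof}

\begin{prop}\label{prop:hyp}
For large $n$, the orbifold $\mathcal O$ is hyperbolic.
\end{prop}

\begin{proof}
By Lemma \ref{lem:link}, the exterior of $L'$ is irreducible, boundary-irreducible, atoroidal and anannular, and it is not Seifert fibered. All cone orders are three. By Lemma \ref{lem:same}, every closed surface transverse to $L'$ meets it an even number of times. So an orientable closed 2-suborbifold of nonnegative Euler characteristic is a sphere or torus disjoint from $L'$, or a sphere meeting $L'$ twice.

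A sphere disjoint from $L'$ bounds a ball in the exterior. A sphere meeting $L'$ twice gives a boundary-parallel annulus, so it bounds a ball containing an unknotted singular arc. A torus is compressible or boundary-parallel in the exterior, and in both cases it is compressible in $\mathcal O$. Hence $\mathcal O$ is irreducible and atoroidal. It is closed and orientable with nonempty singular locus, so it is geometric by the orbifold theorem \cite{BLP}.

The holonomy group of the spherical CR-structure on $\mathcal O$ contains $\gamma_0$ and $\gamma_2$. They generate $\Z_3*\Z_3$, by ping-pong with the two sides of $\Sigma_1$. So $\pi_1^{\rm orb}(\mathcal O)$ is not virtually solvable. If $\mathcal O$ is not hyperbolic, it is therefore modeled on $\mathbb H^2\times\R$ or $\widetilde{\mathbf{SL}}_2$, and it is Seifert fibered. A singular circle of order three in a Seifert fibered orbifold is a fiber. Then $M-L'$ would be Seifert fibered, which is a contradiction.
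\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:stein} and \ref{thm:main}]
By Lemma \ref{lem:klein}, $Y_3=\overline X_\Gamma$ for a convex cocompact group $\Gamma$. Lemma \ref{lem:same} and Proposition \ref{prop:hyp} give the three properties in Theorem \ref{thm:stein}. The link $L'$ has $n-1$ more components than $L$, so infinitely many orbifolds arise.

In Theorem \ref{thm:main}, the implication (1)$\Rightarrow$(3) follows by applying Theorem \ref{thm:stein} to a Stein filling. The implication (3)$\Rightarrow$(2) is immediate, and (2)$\Rightarrow$(1) is Proposition \ref{prop:fill}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ac} M. Acosta, \emph{Spherical CR uniformization of Dehn surgeries of the Whitehead link complement}, Geom. Topol. 23 (2019).
\bibitem{Ad} C. Adams, \emph{Thrice-punctured spheres in hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 287 (1985).
\bibitem{BH} S. Bleiler and C. Hodgson, \emph{Spherical space forms and Dehn filling}, Topology 35 (1996).
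\bibitem{BdO} F. Bogomolov and B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. 207 (1997).
\bibitem{BLP} M. Boileau, B. Leeb and J. Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).
\bibitem{BS} D. Burns and S. Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. 33 (1976).
\bibitem{DF} M. Deraux and E. Falbel, \emph{Complex hyperbolic geometry of the figure-eight knot}, Geom. Topol. 19 (2015).
\bibitem{DG} F. Dutenhefner and N. Gusevskii, \emph{Complex hyperbolic Kleinian groups with limit set a wild knot}, Topology 43 (2004).
\bibitem{El90} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990).
\bibitem{El92} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).
\bibitem{EH} J. Etnyre and K. Honda, \emph{On the nonexistence of tight contact structures}, Ann. of Math. 153 (2001).
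\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.
\bibitem{Go83} W. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983).
\bibitem{Go} W. Goldman, \emph{Complex hyperbolic geometry}, Oxford Univ. Press, 1999.
\bibitem{GKL} W. Goldman, M. Kapovich and B. Leeb, \emph{Complex hyperbolic manifolds homotopy equivalent to a Riemann surface},Comm. Anal. Geom. 9 (2001).
\bibitem{Gom} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem{Gr} J. Granier, \emph{Groupes discrets en g\'eom\'etrie hyperbolique: aspects effectifs}, Ph.D. thesis, Universit\'e de Fribourg, 2015.
\bibitem{GLT} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988).
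\bibitem{HLMW} H. Hilden, M. Lozano, J. Montesinos and W. Whitten, \emph{On universal groups and three-manifolds}, Invent. Math. 87 (1987).
\bibitem{Ho} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).
\bibitem{Ka01} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem{Ka} M. Kapovich, \emph{Lectures on complex hyperbolic Kleinian groups}, arXiv:1911.12806.
\bibitem{MX} J. Ma and B. Xie, \emph{The Menger curve and spherical CR uniformization of a closed hyperbolic 3-orbifold}, arXiv:2201.04765.
\bibitem{MX26} J. Ma and B. Xie, \emph{Spherical CR uniformizations of a sequence of hyperbolic 3-manifolds}, arXiv:2608.11571.
\bibitem{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).
\bibitem{QA} J. Quijas-Aceves, \emph{Spherical CR uniformization for 7 links}, arXiv:2611.30797.
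\bibitem{Sch03} R. Schwartz, \emph{Real hyperbolic on the outside, complex hyperbolic on the inside}, Invent. Math. 151 (2003).
\bibitem{Sch07} R. Schwartz, \emph{Spherical CR geometry and Dehn surgery}, Ann. of Math. Studies 165, Princeton Univ. Press, 2007.
\end{thebibliography}

\end{document}
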